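\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Branching points in a multiphase Bernoulli problem]{On the branching set of a multiphase vectorial Bernoulli free boundary problem}
\author{Claude}
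\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider minimizers of the Bernoulli functional among families of vector-valued functions with disjoint supports in $\R^d$. We prove that the free boundaries are $C^{1,1/2}$ near every point where two phases meet, and that the set of branching points is $(d-2)$-rectifiable with locally finite $(d-2)$-dimensional upper Minkowski content. Both statements are optimal. For $d\ge3$, the second one is new also for the scalar two-phase problem. The main step is a strong unique continuation theorem of Baouendi--Rothschild type for nonlinear analytic systems.
\end{abstract}

\maketitle

\section{Introduction}
Let $D$ be a bounded open subset of $\R^d$, $d\ge2$. In a Bernoulli problem with several phases, two phases may share a piece of their boundaries and then separate, leaving between them a cusp where the solution vanishes. We find the optimal regularity of the free boundaries at the points of separation, and the optimal bound on the size of the set of these points, in every dimension and for vector-valued phases.

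\subsection{Setting of the problem}
Fix integers $k_1,\dots,k_n\ge1$ and constants $\Lambda_1,\dots,\Lambda_n>0$. A family $V=(V_1,\dots,V_n)$ with $V_j\in H^1(D,\R^{k_j})$ is \emph{admissible} if $|V_j||V_{j'}|=0$ a.e.\ for $j\ne j'$. Its energy is
\[
J_\Lambda(V,D):=\int_D|\nabla V|^2\,dx+\sum_{j=1}^n\Lambda_j|\Omega_{V_j}|,\qquad \Omega_{V_j}:=\{V_j\ne0\}.
\]
An admissible $U$ is a \emph{minimizer} if $J_\Lambda(U,D)\le J_\Lambda(V,D)$ for all admissible $V$ with $V-U\in H^1_0$.

\begin{definition}
A \emph{contact point} is a point of $D\cap\partial\Omega_{U_j}\cap\partial\Omega_{U_{j'}}$ with $j\neq j'$. A contact point $x$ is a \emph{branching point} if $B_r(x)\cap\{U=0\}$ has positive measure for every $r>0$. The set of branching points, which is closed in $D$, is denoted by $\B$.
\end{definition}

We start from the following theorem of Siclari and Velichkov.

\begin{theorem}[{\cite[main theorem]{SV}}]\label{theo_SV}
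Minimizers exist for every admissible boundary datum and are locally Lipschitz in $D$. No point of $D$ belongs to the boundaries of three phases. Near a contact point, the boundaries of the two phases are $C^{1,\eta}$ graphs for some $\eta>0$.
\end{theorem}

\subsection{A brief account of the literature}
The scalar two-phase problem goes back to \cite{ACF}. Its free boundaries are $C^{1,\eta}$ near contact points by De Philippis, Spolaor and Velichkov \cite{DSV1}. Theorem \ref{theo_SV} combines this with the theory of the vectorial problem \cite{MTV}.

The linearization at a branching point is the Signorini problem, whose solutions are $C^{1,1/2}$ \cite{AC}. The same exponent was obtained for a one-phase free boundary touching a fixed boundary \cite{CS}, and for two ordered phases lying on the same side \cite{FV}. The free boundary of the linear Signorini problem is $(d-2)$-rectifiable with locally finite measure by Focardi and Spadaro \cite{FS}.

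Much less is known about $\B$, even for two scalar phases, because the two boundaries might touch to infinite order. In the plane, Ferreri, Spolaor and Velichkov \cite{FSV3} proved that $\B$ is locally finite, by conformal methods, after \cite{DSV2,FSV1}. For $d\ge3$ they proved in \cite{FSV2} that $\dim_{\mc H}\B\le d-2$ \emph{provided that an analytic hypersurface lies between the two phases}. Without this hypothesis we know of no bound, not even $\mc H^{d-1}(\B)=0$, and for vector-valued phases we know of none in any dimension. A proof has to use analyticity, since the branching set can be very large for $C^\infty$ weights $\Lambda_j$ \cite{FSV3} and for almost minimizers \cite{DEST}.

\subsection{Main results}

\begin{theorem}\label{theo_main}
Let $d\ge2$ and let $U$ be a minimizer.
\begin{enumerate}[(i)]
\item Near every contact point the boundaries of the two phases are $C^{1,1/2}$ graphs, real analytic outside $\B$, and the two functions $U_j$ are $C^{1,1/2}$ up to these graphs.
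\item The set $\B$ is $(d-2)$-rectifiable. For every compact $D'\subset D$ there is $C=C(U,D')$ such that
\[
\big|\{x:\dist(x,\B\cap D')<s\}\big|\le Cs^2\qquad\text{for }0<s\le1.
\]
In particular $\mc H^{d-2}(\B\cap D')<\infty$, and $\B$ is locally finite if $d=2$.
\end{enumerate}
\end{theorem}

Neither the exponent $1/2$ nor the dimension $d-2$ can be improved, see Proposition \ref{prop_sharp}.

\begin{corollary}\label{corol_scalar}
The conclusions of Theorem \ref{theo_main} hold for every minimizer $u\in H^1(D)$ of the two-phase functional $\int_D|\nabla u|^2+\Lambda_1|\{u>0\}|+\Lambda_2|\{u<0\}|$.
\end{corollary}

Indeed $(u^+,u^-)$ is a minimizer in our sense, because a competitor $V$ gives the scalar competitor $|V_1|-|V_2|$ with no larger energy.

\begin{remark}
Theorem \ref{theo_SV} is the only result we take from \cite{SV}. For Corollary \ref{corol_scalar} it can be replaced by \cite[Theorem 1.1]{DSV1}. We do not study one-phase points away from the contact set, for which see \cite{MTV}.
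\end{remark}

We now outline the proof. A hodograph transform turns the problem into an analytic elliptic system in a half-ball, with a Signorini condition relating the \emph{gap} $g\ge0$ between the phases and the \emph{pressure} $\mu\ge0$. The main point, Theorem \ref{theo_UC}, is that $g$ and $\mu$ cannot both vanish to infinite order at a branching point.

The idea comes from Baouendi and Rothschild \cite{BR}; see \cite{Be} for linear analytic operators. If $g$ and $\mu$ are the Cauchy data of a harmonic function, suitable Taylor coefficients of $\mu$ at $0$ are negative moments of $g$, up to errors of exponential size. If they all vanish and $g\ge0$, then $g=0$ near $0$. In our case $\mu$ depends nonlinearly on $g$, and the linearized system has only H\"older coefficients. We therefore remove $g$ from a ball, which makes the solution analytic there, and put it back one thin shell at a time. Using complex deformations, we construct a combination of Taylor coefficients of $\mu$ to which all shells, except a few outer ones, contribute with the same sign.

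Once infinite order is excluded, we subtract an analytic solution with $g=\mu=0$, chosen at each point and scale. The remainder has a bounded and almost monotone frequency. This gives (i), and (ii) follows by the method of Naber and Valtorta \cite{NV}, in the form used in \cite{DMSV,FS}.

Section \ref{sec_hodo} contains the hodograph transform and Section \ref{sec_holo} the holomorphic extensions. Unique continuation is proved in Section \ref{sec_UC}, part (i) in Section \ref{sec_freq} and part (ii) in Section \ref{sec_struct}.

\medskip
\textbf{Notation:} Points of the half-space are $X=(\xi,y)\in\R^{d-1}\times[0,\infty)$, and we identify $\xi$ with $(\xi,0)$. Open balls of $\R^{d-1}$ are $B_r'(c)$, and $B_r^+(c):=B_r(c)\cap\{y\ge0\}$. The center is omitted if it is $0$. We write $f_r(X):=f(rX)/r$. On a half-ball of radius $r$ we use the scaled norm $|f|_\alpha:=\sup|f|+r^\alpha[f]_{C^{0,\alpha}}$. Products of complex vectors and matrices are bilinear.

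\section{Hodograph transform and a Signorini system}\label{sec_hodo}
Let $x_0$ be a contact point. By Theorem \ref{theo_SV} only two phases meet a small ball around $x_0$. We label them $1$ and $2$, set $k:=k_1+k_2$, and assume $\eta<1/2$. As the phases are disjoint, there are orthonormal coordinates $(\xi,x_d)$ centered at $x_0$ in which, locally,
\[
\Omega_{U_1}=\{x_d>f_1(\xi)\},\quad\Omega_{U_2}=\{-x_d>f_2(\xi)\},\quad f_1+f_2\ge0,\quad f_j(0)=0,\quad\nabla f_j(0)=0.
\]
The branching points are the contact points lying over $\partial\{f_1+f_2>0\}$. Each $U_j$ is harmonic in $\Omega_{U_j}$, hence $C^{1,\eta}$ up to the boundary. Let $q_j(\xi)$ be the value of $|\nabla U_j|^2-\Lambda_j$ at the point of $\partial\Omega_{U_j}$ over $\xi$.

\begin{lemma}\label{lemma_q}
We have $q_1=q_2=:q\ge0$ and $q(f_1+f_2)=0$. In particular $q=0$ at branching points.
\end{lemma}
\begin{proof}
Let $\phi_1,\phi_2$ be smooth and supported near $0$. Deform each $U_j$ by a diffeomorphism which, near $\partial\Omega_{U_j}$, is the vertical shift replacing $f_j$ by $f_j+t\phi_j$. For small $t>0$ the result is admissible if $f_1+f_2+t(\phi_1+\phi_2)\ge0$. By Hadamard's formula the energy changes by $t\int(q_1\phi_1+q_2\phi_2)\,d\xi+o(t)$. Now take in turn $\phi_1=-\phi_2$, then $\phi_j\ge0$, and then $\phi_j$ supported in $\{f_1+f_2>0\}$.
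\end{proof}

We shall deal with maps $\A=(\A^i_l)$ satisfying
\begin{equation}\label{hyp_A}
\A:\C^{k\times d}\to\C^{k\times d}\text{ is holomorphic near $0$, real on real matrices, and }\A(P)=P+O(|P|^2),
\end{equation}
and with the system
\begin{equation}\label{prob_W}
\dive\A(\nabla W)=0\ \text{ in }\{y>0\},\qquad \A^2_d(\nabla W)=0,\quad W^3=\dots=W^k=0\ \text{ on }\{y=0\}.
\end{equation}
The \emph{gap} and the \emph{pressure} of $W$ are $g:=W^1(\cdot,0)$ and $\mu:=-\A^1_d(\nabla W)(\cdot,0)$.

\begin{proposition}\label{prop_hodo}
There are a map $\A$ as in \eqref{hyp_A}, depending only on $k_j$ and $a_j:=(\Lambda_j+q(0))^{1/2}$, and a $C^{1,\eta}$ solution $W$ of \eqref{prob_W} near $0$ with $W(0)=0$ and $\nabla W(0)=0$, such that:
$f_1$ and $f_2$ are linear combinations of $W^1(\cdot,0)$ and $W^2(\cdot,0)$, while $g$ and $\mu$ are positive multiples of $f_1+f_2$ and $q-q(0)$. In particular, if $x_0\in\B$, then
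\begin{equation}\label{eq_Sign}
g\ge0,\qquad\mu\ge0,\qquad g\mu=0 .
\end{equation}
\end{proposition}
\begin{proof}
Reflect the second phase in $\{x_d=0\}$, and apply an orthogonal map of $\R^{k_j}$ so that $\nabla U_j(0)=a_je_1\otimes e_d$. As in \cite{KN}, define $w_j$ and $v_j$, with values in $\R$ and $\R^{k_j-1}$, by
\[
U_j\big(\xi,y+w_j(\xi,y)\big)=a_j\big(y,v_j(\xi,y)\big).
\]
These functions are $C^{1,\eta}$ and vanish at $0$ with their gradients. On $\{y=0\}$ we have $w_j=f_j$ and $v_j=0$. In the new variables the Dirichlet energy has density $a_j^2(1-\partial_yw_j+2\mc F(\nabla w_j,\nabla v_j))$, where
\[
\mc F(\nabla w,\nabla v):=\frac{|\nabla w|^2+|v_y|^2+|(1+w_y)\nabla_\xi v-v_y\otimes\nabla_\xi w|^2}{2(1+w_y)} .
\]
So $(w_j,v_j)$ solves the Euler--Lagrange system of $\mc F$ in $\{y>0\}$. On $\{y=0\}$,
\[
-2a_j^2\,\frac{\partial\mc F}{\partial w_y}=a_j^2\,\frac{(1+|\nabla_\xi w_j|^2)(1+|\partial_yv_j|^2)}{(1+\partial_yw_j)^2}-a_j^2=|\nabla U_j|^2-a_j^2=q-q(0).
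\]
With $a:=(a_1^2+a_2^2)^{1/2}$, set
\[
W:=\Big(\frac{a_1a_2}{a}(w_1+w_2),\ \frac{a_1^2w_1-a_2^2w_2}{a},\ a_1v_1,\ a_2v_2\Big).
\]
Then $\sum_ja_j^2\mc F(\nabla w_j,\nabla v_j)=\frac12|\nabla W|^2+O(|\nabla W|^3)$ is a rational function of $\nabla W$. Let $\A$ be its gradient. On $\{y=0\}$ the chain rule gives $\A^2_d(\nabla W)=0$ and $\mu=\frac{a}{2a_1a_2}(q-q(0))$.
\end{proof}

\section{Holomorphic extensions}\label{sec_holo}
In this section $\A$ is any map satisfying \eqref{hyp_A}, and $\alpha:=\eta/2$. Let $\mc I\subset\{1,\dots,k\}$. A \emph{test function} is a $\C^k$-valued $H^1$ function $\varphi$ with $\varphi^i=0$ on $\{y=0\}$ for $i\in\mc I$. Let $\mc O$ be relatively open in the half-space. An \emph{$\mc I$-solution} in $\mc O$ is a map $M\in C^{1,\alpha}(\mc O,\C^k)$ such that $M^i=0$ on $\{y=0\}$ for $i\in\mc I$, and $\int\A(\nabla M):\nabla\varphi=0$ for all test functions compactly supported in $\mc O$. A solution of \eqref{prob_W} is a $\{1,3,\dots,k\}$-solution where $g=0$, and a $\{3,\dots,k\}$-solution where $\mu=0$.

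We solve auxiliary problems in the periodic slab $\mc T:=(\R/8\mathbb Z)^{d-1}\times[0,4]$, where solutions and test functions are required to vanish on $\{y=4\}$. For linear systems with coercive complex $C^{0,\alpha}$ coefficients we use freely the Lax--Milgram lemma and the local and global Schauder estimates.

\subsection{Complex deformations}
The next lemma combines the parameter trick \cite{An} with complex scaling \cite{SZ}.

\begin{lemma}\label{lemma_def}
Let $\mc O\subset B_2^+$ be relatively open, $S\subset\mc O$ compact, and $Z\subset\C^l$ a bounded convex open set containing $0$. Let $F_\zeta$ be maps from the half-space to $\C^d$, smooth in $(\zeta,X)$, holomorphic in $\zeta$ near $\overline Z$, and equal to the identity outside $S$. Assume that $F_\zeta$ is a diffeomorphism of the half-space for real $\zeta\in Z$, and that, for all $\zeta\in\overline Z$, $DF_\zeta$ is invertible and
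\[
a_\zeta:=\det(DF_\zeta)\,DF_\zeta^{-1}DF_\zeta^{-T}
\]
has positive definite real part. Then, for every $\mc I$-solution $M$ with $\|M\|_{C^{1,\alpha}(\mc O)}$ small enough, $\zeta\mapsto M\circ F_\zeta$ extends from real $\zeta$ to a holomorphic map $Z\to C^{1,\alpha}(S)$, bounded by $C\|M\|_{C^{1,\alpha}(\mc O)}$.
\end{lemma}
\begin{proof}
Let $\tilde M:=\chi M$, where $\chi\in C_c^\infty(\mc O)$ equals $1$ near $S$. We look for a test function $M_\zeta\in C^{1,\alpha}(\mc T)$ with
\begin{equation}\label{eq_def}
\int_{\mc T}\det(DF_\zeta)\,\A(\nabla M_\zeta DF_\zeta^{-1}):(\nabla\varphi\,DF_\zeta^{-1})=\int_{\mc T}\A(\nabla\tilde M):\nabla\varphi
\end{equation}
for all test functions $\varphi$. The linear part of the left-hand side is the coercive form $\sum_i\int a_\zeta\nabla M_\zeta^i\cdot\nabla\varphi^i$. So the contraction principle gives a unique small solution, holomorphic in $\zeta$ and bounded by $C\|M\|_{C^{1,\alpha}}$. For real $\zeta$, the difference $\varphi\circ F_\zeta^{-1}-\varphi$ is a test function supported in $S$. A change of variables then shows that $\tilde M\circ F_\zeta$ solves \eqref{eq_def}, so it equals $M_\zeta$.
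\end{proof}

The \emph{Lie norm} of $z=a+ib\in\C^{d-1}$ is $L(z):=(|a|^2+|b|^2+2|a\wedge b|)^{1/2}$. In orthonormal coordinates on a real plane containing $a$ and $b$, it equals $\max|z_1\pm iz_2|$. We have $L(\lambda\theta)=|\lambda|$ for $\lambda\in\C$ and real unit vectors $\theta$. Since $L(a+itb)$ is nondecreasing in $t\ge0$, holomorphic extensions of one function to different Lie balls with real centers agree on the overlaps.

\begin{proposition}\label{prop_Lie}
For every $\delta\in(0,1)$ there are $\e_\delta,C_\delta>0$ such that the following holds. If $M$ is an $\mc I$-solution in $B_r^+(c)$ and $|\nabla M|_\alpha\le\e_\delta$, then $\nabla M(\cdot,0)$ extends holomorphically to $\{L(z-c)<(1-\delta)r\}$, where it is bounded by $C_\delta|\nabla M|_\alpha$.
\end{proposition}
\begin{proof}
We may assume that $c=0$, $r=1$, $M(0)=0$, and prove the claim with $5\delta$ in place of $\delta$. First apply Lemma \ref{lemma_def} to $F_\zeta(X)=X+\phi(X)(\zeta,0)$, where $\zeta\in\C^{d-1}$ is small and the cut-off $\phi$ equals $1$ near $0$. It shows that $\nabla M(\cdot,0)$ is analytic near $0$. Let $\sum_lP_l$ be its expansion in homogeneous polynomials.

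Next let $b>0$ be small and let $F_\zeta(X)=e^{\zeta\phi(|X|)}X$, where $0\le\phi\le1$, $\phi=1$ on $[0,1-\delta b]$, $\phi=0$ near $[1,\infty)$, and $|\phi'|\le2/(\delta b)$. In a real orthonormal frame whose first vector is $X/|X|$,
\[
a_\zeta=e^{(d-2)\zeta\phi}\operatorname{diag}(\lambda^{-1},\lambda,\dots,\lambda),\qquad\lambda:=1+\zeta|X|\phi'.
\]
For $\zeta\in i[-b,b]$ we have $|\arg\lambda|\le\arctan(2/\delta)$. Hence, if $db<\pi/2-\arctan(2/\delta)$, Lemma \ref{lemma_def} applies in a thin rectangle around $i[-b,b]$. So $M^\zeta:=e^{-\zeta}M(e^\zeta\,\cdot)$ extends holomorphically to this rectangle, with values in $C^{1,\alpha}(B^+_{1-\delta b})$. By the identity theorem each $M^\zeta$ is an $\mc I$-solution, and $(M^\zeta)^{\zeta'}=M^{\zeta+\zeta'}$ for small real $\zeta'$.

We can therefore repeat the construction starting from $M^{\pm ib}$. After at most $4/b$ steps, $M^\zeta$ is defined in $B^+_{1-4\delta}$ for $\zeta$ near $i[-\pi,\pi]$. Thus, for every real unit vector $\theta$, the function $\zeta\mapsto\nabla M(e^\zeta\theta,0)$ extends holomorphically to $\{\re\zeta<\log(1-4\delta),\,|\im\zeta|\le\pi\}$, with the bound $C|\nabla M|_\alpha$. For very negative $\re\zeta$ it equals $\sum_le^{l\zeta}P_l(\theta)$, so it is a holomorphic function of $e^\zeta$ in the disc of radius $1-4\delta$. This gives $|P_l(\theta)|\le C(1-4\delta)^{-l}|\nabla M|_\alpha$.

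Finally, $|P_l(z)|\le L(z)^l\sup_\theta|P_l(\theta)|$, as in \cite{Si}. Indeed, on a complexified real plane $\{L\le1\}$ is a bidisc whose distinguished boundary consists of the points $e^{it}\theta$. So the series converges, with the required bound, in $\{L<1-5\delta\}$.
\end{proof}

\begin{remark}\label{rem_lin}
If $V$ solves the problem linearized at an $\mc I$-solution $M$, then $(M,tV)$ is a solution for the map $(P,P')\mapsto(\A(P),D\A(P)P')$, which also satisfies \eqref{hyp_A}. Choosing $t$ suitably, we see that Lemma \ref{lemma_def} and Proposition \ref{prop_Lie} apply to $V$ whenever $M$ is small, with bounds proportional to the norm of $V$.
\end{remark}

\subsection{The pressure as a function of the gap}\label{subsec_kernel}
Until the end of Section \ref{sec_UC} we take $\mc I=\{1,3,\dots,k\}$. The parameter $\e>0$ is small, and the constants $C$ do not depend on it. Let $W$ be a real solution of \eqref{prob_W} with $\|W\|_{C^{1,\eta}(B_2^+)}\le\e^2$. Let $\tilde W:=\chi W$, where $\chi\in C^\infty_c(B_2^+)$ is a fixed nonnegative cut-off equal to $1$ on $B_1^+$. We still write $g$ for $\tilde W^1(\cdot,0)$.

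Let $\mc G$ be the open ball of radius $\e$ in the space of complex $C^{1,\alpha}$ functions on $\mc T\cap\{y=0\}$. For $h\in\mc G$, the contraction principle gives a unique $M_h$ with $\|M_h\|_{C^{1,\alpha}(\mc T)}\le C\e$ such that $M_h^1=h$ and $M_h^3=\dots=M_h^k=0$ on $\{y=0\}$, and
\[
\int_{\mc T}\big(\A(\nabla M_h)-\A(\nabla\tilde W)\big):\nabla\varphi=0\quad\text{for all test functions }\varphi.
\]
Set $\mu_h:=-\A^1_d(\nabla M_h)(\cdot,0)$. Both $M_h$ and $\mu_h$ are holomorphic in $h$, and $\mu_g=\mu$ on $B_1'$. If $h=0$ on $B_r'(c)\subset B_1'$, then $M_h$ is an $\mc I$-solution in $B_r^+(c)$.

\begin{lemma}\label{lemma_kernel}
There are dimensional constants $c_d>0$ and $\beta\in(0,1/10)$ with the following property. Let $\delta\in(0,1)$ and let $\e$ be small, depending on $\delta$. Then there is a continuous kernel $K_h(\xi,p)$, $\xi\ne p$, holomorphic in $h\in\mc G$ and real for real $h$, such that:
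\begin{enumerate}[(i)]
\item the derivative of $h\mapsto\mu_h(\xi)$ in a direction $b$ is $-\int K_h(\xi,p)b(p)\,dp$ if $\xi\notin\operatorname{supp}b$;
\item $\big|K_h(\xi,p)-c_d|\xi-p|^{-d}\big|\le C\e|\xi-p|^{-d}+C$ for $\xi,p\in B_1'$;
\item if $p\in B_1'$ and $h=0$ on $B_r'(c)\subset B_1'\setminus\{p\}$, then $K_h(\cdot,p)$ extends holomorphically to $\{L(z-c)<(1-\delta)r\}$, with the bound $C_\delta|z-p|^{-d}$;
\item if $h=0$ on $B'_{2\varrho}(p)\subset B_1'$ and $0<|\xi-p|<\varrho$, then $\zeta\mapsto K_h(p+e^\zeta(\xi-p),p)$ extends holomorphically to $\{|\zeta|<3\beta\}$. Its values $K_h^\pm(\xi,p)$ at $\zeta=\pm2i\beta$ have the extension property in (iii) for all balls $B_r'(c)\subset B'_\varrho(p)\setminus\{p\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A:=D\A(\nabla M_h)$, so that $\|A-\mathrm{Id}\|_{C^{0,\alpha}}\le C\e$. The derivative $V_b$ of $M_h$ in the direction $b$ solves the linear problem with coefficients $A$ and datum $V_b^1=b$. The derivative of $\mu_h$ is $-(A\nabla V_b)^1_d$.

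Let $r\le1$, let $b$ be supported in $B'_{r/2}(p)$, and let $G\in L^2(\mc T)$ vanish on $B_r^+(p)$. Let $Y$ be the test function with $\int(A^T\nabla Y-G):\nabla\varphi=0$ for all test functions $\varphi$. Integrating by parts,
\[
\int_{\mc T}G:\nabla V_b=\int_{\{y=0\}}b\,(A^T\nabla Y)^1_d .
\]
On $B^+_{r/2}(p)$ the energy and Schauder estimates give $|\nabla Y|_\alpha\le Cr^{-d/2}\|G\|_{L^2}$. They also show that $\nabla Y$ differs from its counterpart for $A=\mathrm{Id}$ by at most $C\e r^{-d/2}\|G\|_{L^2}$. So we may let $b$ tend to the Dirac mass at $p$. We obtain a solution $V_p$ of the linear problem away from $p$, with zero boundary data, such that
\[
\|\nabla V_p\|_{L^2(\mc T\setminus B_r^+(p))}+\e^{-1}\|\nabla(V_p-V_p^0)\|_{L^2(\mc T\setminus B_r^+(p))}\le Cr^{-d/2}.
\]
Here $V_p^0$ is $e_1$ times the Poisson kernel of $\mc T$, which is $c_dy|X-p|^{-d}$ plus a smooth function. At distance $r$ from $p$, the Schauder estimates bound the scaled norms of $\nabla V_p$ and $\nabla(V_p-V_p^0)$ by $Cr^{-d}$ and $C\e r^{-d}$. Hence $K_h(\xi,p):=(A\nabla V_p)^1_d(\xi,0)$ satisfies (i) and (ii).

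For (iii), apply Proposition \ref{prop_Lie} and Remark \ref{rem_lin} in $B^+_{(1-\delta/2)r}(c)$, whose distance from $p$ is at least $\delta|c-p|/2$.

For (iv), move $p$ to the origin. On every half-annulus around $p$, rescaled to unit size, apply Lemma \ref{lemma_def} with $F_\zeta(X)=e^{\zeta\phi(|X|)}X$, where $\phi\in C_c^\infty((1/4,2))$ is fixed and equals $1$ near $[1/2,1]$. This is allowed for $|\zeta|<3\beta$ with $\beta$ dimensional. The resulting extensions of $e^{-\zeta}(M_h,V_p)(e^\zeta\,\cdot)$ agree on the overlaps of the half-annuli. They satisfy the same equations and, up to a constant, the same scaled bounds as $(M_h,V_p)$. So the proof of (iii) applies to them.
\end{proof}

Let $\mc C:=\{Z\in\C^{d-1}:Z\cdot Z\notin(-\infty,0]\}$. Every $Z\in\mc C$ satisfies $L(Z-c)<|c|$ for some real $c$. This is clear if $d=2$. Otherwise, in plane coordinates, $Z\in\mc C$ means that $Z_1+iZ_2$ and $\overline{Z_1-iZ_2}$ lie in an open half-plane with $0$ on its boundary. They therefore lie in a disc with center $c_1+ic_2$ and radius $|c|$. By compactness and scaling, Lemma \ref{lemma_kernel} gives the following.

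\begin{corollary}\label{corol_cone}
For every compact $Q\subset\mc C$ there is $c_Q>0$, depending only on $Q$, such that the following holds for small $\e$. If $h=0$ on $B'_{2\varrho}(p)\subset B_1'$, then $K_h(p+Z,p)$ and $K_h^\pm(p+Z,p)$ are holomorphic in $Z$, and bounded by $C|Z|^{-d}$, near $\bigcup_{0<t\le c_Q\varrho}tQ$.
\end{corollary}

\subsection{Spherical means}
For $p\in B_1'\setminus\{0\}$, $R:=|p|$ and real $s$, define the even functions
\[
m_h(s):=\int_{\mathbb S^{d-2}}\mu_h(s\theta)\,d\theta,\qquad\kappa_{h,p}(s):=\int_{\mathbb S^{d-2}}K_h(s\theta,p)\,d\theta\quad(|s|<R).
\]
For $\gamma\in(0,1)$ let $\mc E_\gamma:=\{\rho e^{i\varphi}:0\le\rho<e^{-\gamma|\sin\varphi|}\}$. The point of (ii) and (iii) below is that $\kappa_{h,p}$ extends \emph{beyond} the circle $|s|=R$.

\begin{proposition}\label{prop_means}
Let $\gamma,c\in(0,1)$. There are $c_0=c_0(d)>0$ and $C_1=C_1(d,c)$ such that the following holds if $\e$ is small, depending on $\gamma$ and $c$.
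\begin{enumerate}[(i)]
\item If $h=0$ on $B_r'\subset B_1'$, then $m_h$ extends holomorphically to $r\mc E_\gamma$, with the bound $C$. If also $r\le R$, then so does $\kappa_{h,p}$, with the bound $C(R-|s|)^{-d}$.
\item If $h=0$ on $B'_{R+2\varrho}\subset B_1'$ and $0<\varrho\le R$, then $\sigma\mapsto\kappa_{h,p}(R-\sigma)$ extends holomorphically to $\{0<|\sigma|<c_0\varrho,\ |\arg\sigma|<\pi/2+\beta\}$, with the bound $CR^{2-d}|\sigma|^{-2}$.
\item If $h=0$ on $B'_{C_1R}\subset B_1'$, then $\kappa_{h,p}$ extends holomorphically to $\{|s|<2R,\ |\re s|<(1-c)R\}$, with the bound $CR^{-d}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Apply Proposition \ref{prop_Lie} and Lemma \ref{lemma_kernel}(iii) to the balls $B'_{r-|a|}(a\theta)$, $a\in(-r,r)$. The integrands extend to the union of the discs $\{|s-a|<(1-\delta)(r-|a|)\}$. Since $\partial\mc E_\gamma$ meets the unit circle only at $\pm1$, and transversally, this union contains $r\mc E_\gamma$ for small $\delta$.

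(ii) We may assume $p=Re_1$. Let $d\ge3$; for $d=2$ the argument is the same, with $a\in\{0,\pi\}$ and no integration. We have
\[
\kappa_{h,p}(R-\sigma)=\int_{\mathbb S^{d-3}}\int_0^\pi K_h(z,p)\sin^{d-3}a\,da\,de,\qquad z:=(R-\sigma)(\cos a,e\sin a),
\]
and, for small complex $a$,
\begin{equation}\label{eq_zp}
z-p=(-\sigma,Rae)+O\big(|a|(|\sigma|+R|a|)\big).
\end{equation}
Consider the unit vectors $(-\sigma,be)$ such that either $|\arg\sigma|\le\pi/2-\beta$ and $b\ge0$, or $\arg\sigma,\arg b\in[0,2\beta]$, where $\sigma$ or $b$ may vanish. They form a compact subset of $\mc C$. Apply Corollary \ref{corol_cone} to a compact neighborhood $Q\subset\mc C$ of it. Let $a_0:=c'\varrho/R$, where $c_0\ll c'\ll1$ are dimensional.

For $a\in[a_0,\pi]$, the point $z$ lies in a small Lie ball around its value at $\sigma=0$. So this part of the integral is holomorphic in the whole disc $|\sigma|<c_0\varrho$. By \eqref{eq_zp}, the integral over $[0,a_0]$ is holomorphic in the part of this disc where $|\arg\sigma|<\pi/2-\beta$.

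Now let $\arg\sigma=2\beta$. By Cauchy's theorem we can replace $[0,a_0]$ by the segment $e^{2i\beta}[0,a_0]$ followed by an arc of the circle $|a|=a_0$. By \eqref{eq_zp}, the integral over the arc is holomorphic in the whole disc. On the segment, $e^{-2i\beta}(z-p)$ lies in a thin conic neighborhood of the real vectors, so the identity theorem gives
\[
K_h(z,p)=K_h^+\big(p+e^{-2i\beta}(z-p),p\big).
\]
By Corollary \ref{corol_cone}, the right-hand side is holomorphic for $|\arg\sigma-2\beta|<\pi/2-\beta$. This extends $\kappa_{h,p}$ up to the angle $\pi/2+\beta$. Negative angles are treated symmetrically with $K_h^-$. On all these contours the integrand is bounded by $C|a|^{d-3}(|\sigma|+R|a|)^{-d}$, which gives the estimate.

(iii) Let $\nu:=s/(2R)$ and, for $\theta=(\theta_1,\theta'')\in\mathbb S^{d-2}$,
\[
\Theta_s(\theta):=\big(\theta_1+\nu(1-\theta_1^2),\ \lambda\theta''\big),\qquad\lambda:=\sqrt{1-\nu(1+\theta_1)}\sqrt{1+\nu(1-\theta_1)} .
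\]
Both radicands have positive real part when $|\re s|<R$. A computation gives
\[
\Theta_s\cdot\Theta_s=1,\qquad(s\Theta_s-p)\cdot(s\Theta_s-p)=(R-s\theta_1)^2.
\]
For real $|s|<R$, $\Theta_s$ is a diffeomorphism of the sphere, and changing variables we get
\[
\kappa_{h,p}(s)=\int_{\mathbb S^{d-2}}K_h(s\Theta_s(\theta),p)\,(1-2\nu\theta_1)\lambda^{d-3}\,d\theta .
\]
For $s$ as in the statement we have $\re(R-s\theta_1)\ge cR$, so $(s\Theta_s-p)/R$ stays in a fixed compact subset of $\mc C$. We conclude by Corollary \ref{corol_cone}.
\end{proof}

\section{Strong unique continuation}\label{sec_UC}
The following theorem is the key result of the paper. Of the conditions \eqref{eq_Sign} it uses only the first.

\begin{theorem}\label{theo_UC}
Let $\A$ satisfy \eqref{hyp_A}, and let $W$ be a real $C^{1,\eta}$ solution of \eqref{prob_W} near $0$ with $W(0)=0$, $\nabla W(0)=0$ and $g\ge0$. If $g$ and $\mu$ are $O(|\xi|^l)$ for every $l$, then $g=\mu=0$ near $0$.
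\end{theorem}

We keep the setting of Section \ref{subsec_kernel}. Given an integer $\tau\ge1$ and $r_1\in[1/4,1]$, we define, for $f$ holomorphic near $0$,
\[
\mc Lf:=\frac1{2\pi i}\oint f(s)\Big(\frac{s}{2r_1}+\frac{r_1}{2s}\Big)^{2\tau}\frac{ds}s .
\]
This is a finite combination of Taylor coefficients of $f$. At $s=r_1e^{-\zeta}$ the weight equals $\cosh^{2\tau}\zeta$, and
\begin{equation}\label{eq_cosh}
|\cosh(u+i\varphi)|^2=\cosh^2u-\sin^2\varphi .
\end{equation}

\subsection{Two estimates for $\mc L$}

\begin{lemma}\label{lemma_upper}
There is an absolute constant $C_0$ such that, for small $\gamma$, $u\ge0$ and $f$ holomorphic in $r_1e^{-u}\mc E_\gamma$,
\[
|\mc Lf|\le C(\cosh u)^{(2+C_0\gamma)\tau}\sup|f| .
\]
\end{lemma}
\begin{proof}
Push the contour to the boundary. By \eqref{eq_cosh}, we need $\cosh^2(u+\gamma a)-a^2\le(\cosh u)^{2+C_0\gamma}$ for $a\in[0,1]$. If $u\ge1$, the left-hand side is at most $e^{2\gamma}\cosh^2u$. If $u\le1$, it is at most $\cosh^2u+C\gamma a(u+\gamma a)-a^2\le\cosh^2u+C\gamma^2u^2$.
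\end{proof}

\begin{lemma}[Positivity]\label{lemma_pos}
The following holds if $\e$ is small enough and $\tau$ is large enough. Let $t\ge\tau^{-1/4}$, let $|p|=r_1e^{-t}$, and let $h\in\mc G$ be real and vanish on $B'_{r_1e^{-t/2}}$. Then $\mc L\kappa_{h,p}\ge\cosh^{2\tau}t$.
\end{lemma}
\begin{proof}
Let $R:=|p|$, $T:=\tanh t\ge\tau^{-1/4}/2$ and $f(\zeta):=R^d\kappa_{h,p}(Re^{-\zeta})$. Since $\kappa_{h,p}$ is even,
\[
R^d\mc L\kappa_{h,p}=\frac1{\pi i}\int_\Gamma f(\zeta)\cosh^{2\tau}(t+\zeta)\,d\zeta ,
\]
where $\Gamma$ is any path from a point $b-i\pi/2$ to $b+i\pi/2$, $b\in\R$, such that $f$ is holomorphic on it and to its right.

Apply Proposition \ref{prop_means}(ii) with $\varrho=RT/4$. For a small dimensional $c_1$, the function $f$ is holomorphic and bounded by $C|\zeta|^{-2}$ in
\[
S:=\{0<|\zeta|<3c_1T,\ |\arg\zeta|<\pi/2+\beta/2\}.
\]
Integrating Lemma \ref{lemma_kernel}(ii) over spheres, we find a dimensional $c_d'>0$ such that, uniformly in all the data,
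\begin{equation}\label{eq_real}
\zeta^2f(\zeta)=c'_d+O(\e)+o(1)\qquad\text{as }\zeta\to0^+\text{ along the real axis}.
\end{equation}

The inner part $\Gamma_0$ of our path consists of the two segments
\[
\arg\zeta=\pm(\pi/2+\beta/4),\qquad|\zeta|\ge(2\tau T)^{-1},\qquad|\im\zeta|\le c_1T,
\]
joined by the arc of $|\zeta|=(2\tau T)^{-1}$ that crosses the positive axis. The outer part starts from the two ends of $\Gamma_0$. It runs horizontally, inside $S$, to a curve $\re\zeta=b(\im\zeta)$, and follows this curve up to $\im\zeta=\pm\pi/2$. The choice of the curve depends on a large dimensional constant $t_0$.

\textbf{Case 1: $t\ge t_0$.} Take $b\equiv-c_2$, where $c_2\ll c_1^2$ is dimensional. The points on $\Gamma$ or to its right that are not in $S$ satisfy $|e^{-\zeta}|<2$ and $|\re e^{-\zeta}|<1-c$, with $c$ dimensional. So Proposition \ref{prop_means}(iii) applies, if $e^{t_0/2}\ge C_1$. On the outer part we get $|f|\le C$ and $|\cosh(t+\zeta)|\le\cosh(t-c_2)$.

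\textbf{Case 2: $t<t_0$.} Take $b(\varphi)=2\gamma|\sin\varphi|$ and use Proposition \ref{prop_means}(i) with $r=R$. On the outer part $a:=|\sin\im\zeta|\ge c_1T/2$, so $|f|\le CT^{-d}$. If $\gamma$ is a small dimensional constant, \eqref{eq_cosh} gives
\[
|\cosh(t+\zeta)|^2\le\cosh^2t+C\gamma a(T+a)-a^2\le\cosh^2t-a^2/2 .
\]

In both cases the outer part contributes at most $CT^{-d}e^{-c\tau T^2}\cosh^{2\tau}t$, which is $o(1)\cosh^{2\tau}t$ as $\tau\to\infty$.

On $\Gamma_0$ we substitute $\zeta=v/(2\tau T)$, and we consider any sequence of data with $\e\to0$ and $\tau\to\infty$. Then $\tau T^2\to\infty$, so
\[
\frac{\cosh^{2\tau}(t+\zeta)}{\cosh^{2\tau}t}=(\cosh\zeta+T\sinh\zeta)^{2\tau}\to e^v .
\]
This ratio is bounded by $Ce^{-c|v|}$ on $\Gamma_0$, because $|\cosh(t+\zeta)|\le\cosh(t+\re\zeta)$. The functions $v\mapsto\zeta^2f(\zeta)$ are uniformly bounded. By \eqref{eq_real} and Vitali's theorem, they tend to $c_d'$ locally uniformly in $|\arg v|<\pi/2+\beta/2$. Dominated convergence and Hankel's formula $\frac1{2\pi i}\int e^vv^{-2}dv=1$ now give
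\[
R^d\mc L\kappa_{h,p}=(4c_d'+o(1))\,\tau T\cosh^{2\tau}t .
\]
Since $R\le1$ and $\tau T\to\infty$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{theo_UC}}
By interpolation there is $\vartheta=\vartheta(d,\eta)\in(0,1)$ such that, if $\|g\|_{C^{1,\eta}}\le1$ and $\rho\le1$,
\begin{equation}\label{ineq_interp}
\|g\|_{C^{1,\alpha}(B'_\rho)}\le C\rho^{-C}\|g\|^\vartheta_{L^1(B'_\rho)} .
\end{equation}
We fix first a small $\gamma$ with $C_0\gamma\le\vartheta/16$, then $\e$ so small that the results above hold, and then a large integer $\tau_0$. None of these depends on $W$. Consider the property
\[
(\mathrm P_{\tau,r})\qquad\qquad\int_{B'_r}g(p)\cosh^\tau\Big(\log\frac r{|p|}\Big)\,dp\le1 .
\]
Replacing $W$ by $W_r$ with $r$ small, we may assume that $\|W\|_{C^{1,\eta}(B_2^+)}\le\e^2$. Since $g$ vanishes to infinite order, we may also assume $(\mathrm P_{\tau_0,1})$. We claim that
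\begin{equation}\label{eq_claim}
(\mathrm P_{\tau,r})\ \Longrightarrow\ (\mathrm P_{2\tau,re^{-5\omega}})\qquad\text{for }\tau\ge\tau_0,\quad r\in[1/2,1],\quad\omega:=\tau^{-1/4}.
\end{equation}
This proves the theorem. Indeed $5\sum_j(2^j\tau_0)^{-1/4}<\log2$, so $(\mathrm P_{\tau,1/2})$ holds for arbitrarily large $\tau$. As $g\ge0$, this forces $g=0$ on $B'_{1/2}$. Then $\mu$ is analytic there by Proposition \ref{prop_Lie}, so it vanishes too.

\textbf{Step 1. Removing the gap from a ball.}
Assume $(\mathrm P_{\tau,r})$. Set $r_1:=re^{-2\omega}$ and $t=t(p):=\log(r_1/|p|)$. Fix a smooth nondecreasing $\psi$, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. For $u\ge0$ let
\[
h_u(p):=g(p)\,\psi\big(\tau(u-t(p))\big).
\]
Then $h_u=0$ on $B'_{r_1e^{-u}}$. The derivative $\partial_uh_u$ is nonnegative and supported in the shell
\begin{equation}\label{eq_shell}
u-\tfrac1\tau\le t(p)\le u-\tfrac1{2\tau}.
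\end{equation}
The difference $g-h_u$ is supported in the closed ball of radius $\rho=r_1e^{-u+1/\tau}$, and $(\mathrm P_{\tau,r})$ gives $\|g\|_{L^1(B_\rho')}\le\cosh^{-\tau}(u+\omega)$. By \eqref{ineq_interp}, for $\tau_0$ large,
\begin{equation}\label{ineq_hu}
\|g-h_u\|_{C^{1,\alpha}}\le C\tau^2e^{Cu}(\cosh\omega\cosh u)^{-\vartheta\tau}\le e^{-\vartheta\sqrt\tau/4}(\cosh u)^{-\vartheta\tau/2}.
\end{equation}
In particular $\|h_u\|_{C^{1,\alpha}}\le\e/2$.

\textbf{Step 2. Putting it back.}
Proposition \ref{prop_means}(i) and Lemma \ref{lemma_upper} give $|\mc Lm_{h_0}|\le C$.

Next we show that $\mc Lm_{h_u}\to0$ as $u\to\infty$. Let $\rho:=r_1e^{-u}$. Since $g$ vanishes to infinite order, \eqref{ineq_interp} gives $\|g-h_u\|_{C^{1,\alpha}}=O(\rho^l)$ for all $l$. Since $\mu_g=\mu$ also vanishes to infinite order, $m_{h_u}=O(\rho^l)$ on $(-\rho,\rho)$ for all $l$. Moreover $m_{h_u}$ is holomorphic and bounded by $C$ in $|s|<\rho/3$. By the two-constants theorem, $m_{h_u}=O(\rho^l)$ in $|s|\le\rho/6$ for all $l$. So each of its Taylor coefficients tends to $0$.

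By Lemma \ref{lemma_kernel}(i) we conclude that
\begin{equation}\label{ineq_total}
\lim_{\bar u\to\infty}\int_0^{\bar u}\!\!\int\partial_uh_u(p)\,\mc L\kappa_{h_u,p}\,dp\,du=\mc Lm_{h_0}\le C .
\end{equation}

\textbf{Step 3. The sign of the integrand.}
Let $p$ satisfy \eqref{eq_shell}. For every complex $h\in\mc G$ that vanishes on $B'_{r_1e^{-u}}$, Proposition \ref{prop_means}(i) and Lemma \ref{lemma_upper} give
\begin{equation}\label{ineq_rough}
|\mc L\kappa_{h,p}|\le C(\tau e^u)^d(\cosh u)^{(2+C_0\gamma)\tau}\le C\tau^d(\cosh t)^{2\tau+\vartheta\tau/16+d}.
\end{equation}
If $t\le\omega$, this is at most $e^{2\sqrt\tau}$.

If $t\ge\omega$, we compare $h_u$ with $h_{t/2}$, to which Lemma \ref{lemma_pos} applies. Both vanish on $B'_{r_1e^{-u}}$. By \eqref{ineq_hu} and the inequality $\cosh^4(t/2)\ge\cosh t$,
\[
\|h_u-h_{t/2}\|_{C^{1,\alpha}}\le2e^{-\vartheta\sqrt\tau/4}(\cosh t)^{-\vartheta\tau/8}.
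\]
The map $h\mapsto\mc L\kappa_{h,p}$ is holomorphic on the set of $h$ for which \eqref{ineq_rough} was proved. So Cauchy's estimate gives, for $\tau_0$ large,
\[
|\mc L\kappa_{h_u,p}-\mc L\kappa_{h_{t/2},p}|\le C\e^{-1}\tau^de^{-\vartheta\sqrt\tau/4}(\cosh t)^{2\tau-\vartheta\tau/16+d}\le\tfrac12\cosh^{2\tau}t .
\]
Hence $\mc L\kappa_{h_u,p}\ge\frac12\cosh^{2\tau}t$.

\textbf{Step 4. Conclusion.}
We have $\int_0^\infty\partial_uh_u\,du\le g$, with equality where $t\ge0$. So \eqref{ineq_total} and Step 3 yield
\[
\int_{\{t\ge\omega\}}g\,\cosh^{2\tau}t\,dp\le Ce^{2\sqrt\tau}.
\]
For $t\ge3\omega$ we have $\cosh^{2\tau}t\ge\cosh^{2\tau}(3\omega)\cosh^{2\tau}(t-3\omega)\ge e^{6\sqrt\tau}\cosh^{2\tau}(t-3\omega)$. As $r_1e^{-3\omega}=re^{-5\omega}$, this proves \eqref{eq_claim}.\qed

\section{Frequency function and optimal regularity}\label{sec_freq}
From now on all functions are real. We write $\|\cdot\|$ for the norm of $L^2(B_1^+)$, and $H_v(r):=(\fint_{B_r^+}v^2)^{1/2}$.

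\subsection{The linear problem}
A \emph{Signorini solution} is a function $v$, harmonic in $\{y>0\}$, with $v\ge0$, $\partial_yv\le0$ and $v\,\partial_yv=0$ on $\{y=0\}$. We use two classical facts, see \cite{AC} and \cite[Chapter 9]{PSU}. The first is the estimate $\|v\|_{C^{1,1/2}(B^+_{1/2})}\le C\|v\|$. The second is Almgren's identity $(r\partial_r)^2H_v^2=4\fint_{B_r^+}|X\cdot\nabla v|^2$. For $v\not\equiv0$ it gives
\begin{equation}\label{eq_Almgren}
(r\partial_r)^2\log H_v=2H_v^{-2}\min_{c\in\R}\fint_{B_r^+}|X\cdot\nabla v-cv|^2 .
\end{equation}
In particular $\log H_v$ is convex in $\log r$.

\begin{lemma}\label{lemma_Sch}
Let $V\in C^{1,\eta}(\overline{B_1^+},\R^k)$ satisfy \eqref{prob_W} and \eqref{eq_Sign} with $\A(\nabla V)$ replaced by $A(X)\nabla V$. If $\|A-\mathrm{Id}\|_{C^{0,\eta}}$ is small, then $\|V\|_{C^{1,\eta}(B^+_{1/2})}\le C\|V\|$.
\end{lemma}
\begin{proof}
It suffices to bound each component in $C^{1,\eta}(B_{1/2}^+)$ by $C(\|V\|+\|(A-\mathrm{Id})\nabla V\|_{C^{0,\eta}(B_1^+)})$, since the last term can then be absorbed by using interior weighted norms. For $V^2,\dots,V^k$ this is the linear Schauder estimate. For $w:=V^1$ it is known, see \cite{RS}, and we recall the argument.

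Let $F$ be the first row of $(A-\mathrm{Id})\nabla V$. Center the coordinates at a point where $g=\mu=0$. Replacing $(w,F)$ by $(w+F_d(0)y,F-F(0))$, we have $F(0)=0$ and $\nabla w(0)=0$. Then
\[
\sup_rr^{-1-\eta}H_w(r)\le C(\|w\|+\|F\|_{C^{0,\eta}}).
\]
Otherwise, a blow-up at radii where the supremum is almost attained gives an entire Signorini solution $v\not\equiv0$ with $H_v(r)\le r^{1+\eta}$ for all $r>0$. Since $\eta<1/2$, this contradicts the $C^{1,1/2}$ estimate in large balls. In a ball containing no point with $g=\mu=0$, either $g\equiv0$ or $\mu\equiv0$, so the linear estimate applies. The two bounds together give the claim.
\end{proof}

\subsection{Subtracting an analytic solution}
Fix $x_0\in\B$ and let $\B_0:=\B\cap\overline{B_{r_0}(x_0)}$. The radius $r_0$ will be decreased finitely many times. Apply Proposition \ref{prop_hodo} at each $x\in\B_0$. We choose the coordinate frame as a smooth function of the normal at $x$, and the orthogonal maps of $\R^{k_j}$ continuously in $x$. By Lemma \ref{lemma_q} the map $\A$ does not depend on $x$. We obtain solutions $W_x$ on a fixed half-ball, bounded in $C^{1,\eta}$ and continuous in $x$ for the uniform norm. The rescalings $W_{x,r}:=(W_x)_r$ are bounded by $Cr^\eta$ in $C^{1,\eta}(B_1^+)$.

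The gap of $W_{x_0}$ does not vanish identically near $0$. By Theorem \ref{theo_UC} there is an integer $l\ge2$ such that
\begin{equation}\label{eq_finite}
\text{the gap and the pressure of }W_{x_0}\text{ are not both }O(|\xi|^{l-1}).
\end{equation}
Let $\mc Q$ be the space of harmonic polynomial maps $Q=(0,Q^2,\dots,Q^k)$ of degree at most $l$, with $Q^2$ even in $y$ and $Q^3,\dots,Q^k$ odd in $y$. Let $\Pi$ be the orthogonal projection of $L^2(B_1^+,\R^k)$ onto $\mc Q^\perp$. It does not change the first component.

For small $Q\in\mc Q$, let $P=P(Q)$ be the Cauchy--Kovalevskaya solution of $\dive\A(\nabla P)=0$ with
\[
P=Q,\qquad\A^1_d(\nabla P)=\A^2_d(\nabla P)=0,\qquad\partial_yP^i=\partial_yQ^i\ \ (i\ge3)\qquad\text{on }\{y=0\}.
\]
It solves \eqref{prob_W} with $g=\mu=0$, and it plays the role of the analytic solution subtracted in \cite{FSV2}. It is analytic in $(X,Q)$, and $P(Q)=Q+O(\|Q\|^2)$. Moreover $P(Q)_\rho=P(Q_\rho)$, which shows that $P(Q)$ is defined in $B_2$ when $Q$ is small. Hence
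\begin{equation}\label{ineq_P}
\|P(Q)-P(Q')-(Q-Q')\|_{C^2(B_1^+)}\le C(\|Q\|+\|Q'\|)\|Q-Q'\| .
\end{equation}
For small $r$, the inverse function theorem gives a unique small $Q_{x,r}\in\mc Q$ such that
\[
V_{x,r}:=W_{x,r}-P(Q_{x,r})\in\mc Q^\perp .
\]
It is continuous in $(x,r)$ and $\|Q_{x,r}\|\le C\|W_{x,r}\|\le Cr^\eta$. We set $w_{x,r}:=V_{x,r}^1$.

The map $V_{x,r}$ solves a linear system as in Lemma \ref{lemma_Sch}, with $\|A-\mathrm{Id}\|_{C^{0,\eta}}\le Cr^\eta$. Its gap and pressure are those of $W_{x,r}$. Let $v_{x,r}$ be the Signorini solution in $B^+_{1/2}$ that equals $w_{x,r}$ on the spherical part of the boundary. Lemma \ref{lemma_Sch} and a comparison of the two variational inequalities give
\begin{equation}\label{ineq_V}
\|V_{x,r}\|_{C^{1,\eta}(B^+_{1/2})}\le C\|V_{x,r}\|,\qquad\|w_{x,r}-v_{x,r}\|_{H^1(B^+_{1/2})}\le Cr^\eta\|V_{x,r}\| .
\end{equation}
In the same way, the other components of $V_{x,r}$ are within $Cr^\eta\|V_{x,r}\|$, in $H^1(B_{1/2}^+)$, of harmonic functions with the same parity in $y$ as the elements of $\mc Q$.

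For $\rho\in(0,1]$ and $r$ small depending on $\rho$, we also have
\begin{equation}\label{ineq_trans}
\|V_{x,\rho r}-\Pi(V_{x,r})_\rho\|\le C_\rho r^\eta\|V_{x,r}\| ,
\end{equation}
with $C_\rho$ locally bounded. Indeed, let $\tilde Q:=Q_{x,\rho r}-(Q_{x,r})_\rho$. By \eqref{ineq_P}, $(V_{x,r})_\rho-V_{x,\rho r}=\tilde Q+O(r^\eta\|\tilde Q\|)$. Projecting onto $\mc Q$ gives $\|\tilde Q\|\le C_\rho\|V_{x,r}\|$, and applying $\Pi$ gives \eqref{ineq_trans}.

\begin{proposition}[Uniform doubling]\label{prop_doubling}
If $r_0$ is small, then $0<\|V_{x,r}\|\le CH_{w_{x,r}}(1/16)$ for all $x\in\B_0$ and $r\le r_0$.
\end{proposition}
\begin{proof}
Let $\rho\le1/8$ and $\sigma:=\rho^{l-1}$. For large $j$ set
\[
c_j:=\|V_{x,\rho^j}\|,\qquad a_j:=H_{w_{x,\rho^j}}(1/2),\qquad e_j:=C_\rho\rho^{j\eta}c_j .
\]
The projection $\Pi$ annihilates the Taylor polynomials of degree $l$ of the harmonic functions just mentioned. So \eqref{ineq_trans} gives $c_{j+1}\le C_\rho a_j+C\rho^lc_j+e_j$, with $C$ independent of $\rho$. We fix $\rho$ with $C\rho\le1/8$. Then, for large $j$,
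\begin{equation}\label{ineq_rec}
c_{j+1}\le C_\rho a_j+\frac\sigma4c_j,\qquad a_{j+1}\le\sqrt{(a_j+e_j)(a_{j+2}+e_j)}+e_j .
\end{equation}
The second inequality follows from \eqref{ineq_V}, \eqref{ineq_trans} and \eqref{eq_Almgren} for $v_{x,\rho^j}$.

Let $s_j:=\max\{a_j,\sigma c_j/(4C_\rho)\}$. By the first inequality, $\sigma c_{j+1}/(4C_\rho)\le\sigma s_j/2$. Together with the second one, this shows that
\begin{equation}\label{eq_impl}
s_{j+1}>\frac\sigma2s_j\quad\Longrightarrow\quad s_{j+1}=a_{j+1}\quad\text{and}\quad\frac{s_{j+2}}{s_{j+1}}\ge(1-C\rho^{j\eta})\frac{s_{j+1}}{s_j}.
\end{equation}
At $x=x_0$ there are arbitrarily large $j_0$ with $s_{j_0+1}>\sigma s_{j_0}$. Otherwise $c_j=O(\rho^{j(l-1)})$, and \eqref{ineq_V} contradicts \eqref{eq_finite}. Fix such a $j_0$ with $\prod_{j\ge j_0}(1-C\rho^{j\eta})>1/2$. By continuity, $s_{j_0+1}>\sigma s_{j_0}$ for all $x\in\B_0$, if $r_0$ is small. By \eqref{eq_impl} and induction, $s_{j+1}=a_{j+1}>\sigma s_j/2$ for all $j\ge j_0$. Hence $0<c_j\le Ca_{j+2}$.

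For $r\in[\rho^{j+1},\rho^j]$, two applications of \eqref{ineq_trans} now give
\[
\|V_{x,r}\|\le Cc_j\le Ca_{j+2}\le CH_{w_{x,r}}(1/16)+Cr^\eta\|V_{x,r}\|,
\]
and the last term can be absorbed.
\end{proof}

Let $x_j\in\B_0$ and $r_j\to0$. By \eqref{ineq_V} and Proposition \ref{prop_doubling}, a subsequence of $w_{x_j,r_j}/\|V_{x_j,r_j}\|$ converges in $C^1(B^+_{1/2})$ to a Signorini solution $v\not\equiv0$ with $v(0)=0$ and $\nabla v(0)=0$. We call $v$ a \emph{blow-up limit}.

\subsection{The frequency}
For $x\in\B_0$ and $r\le r_0$ define
\[
N(x,r):=\log_2\frac{H_{w_{x,r}}(1/2)}{H_{w_{x,r}}(1/4)} .
\]
It is bounded by Proposition \ref{prop_doubling}. By \eqref{ineq_V} and \eqref{ineq_trans},
\begin{equation}\label{eq_Nv}
N(x,\rho r)=\log_2\frac{H_{v_{x,r}}(\rho/2)}{H_{v_{x,r}}(\rho/4)}+O(r^\eta)\qquad\text{for }\rho\in[1/32,1].
\end{equation}

\begin{proposition}\label{prop_freq}
Let $x\in\B_0$ and $0<r'\le r\le r_0$. Then $N(x,r')\le N(x,r)+Cr^\eta$, and the limit $N(x,0^+)$ exists and is at least $3/2$. Moreover,
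\begin{gather}
\min_{|c|\le C}\int_{B^+_{1/4}}|X\cdot\nabla w_{x,r}-cw_{x,r}|^2\le C\big(N(x,r)-N(x,r/2)+Cr^\eta\big)\|V_{x,r}\|^2,\label{ineq_pinch}\\
\|W_{x,r}\|_{C^{1,\eta}(B^+_{1/2})}\le Cr^{1/2}.\label{ineq_decay}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{eq_Almgren}, the ratio in \eqref{eq_Nv} is nondecreasing in $\rho$. Summing over dyadic scales gives the first claim, and hence the existence of the limit. Up to $O(r^\eta)$, the quantity $N(x,r)-N(x,r/2)$ is the second difference of $\log_2H_{v_{x,r}}$ at the radii $1/8,1/4,1/2$. So \eqref{eq_Almgren} and \eqref{ineq_V} give \eqref{ineq_pinch}; the optimal $c$ is bounded by Proposition \ref{prop_doubling}.

By \eqref{ineq_pinch}, a blow-up limit with fixed center $x$ is homogeneous of degree $N(x,0^+)$. It is $C^{1,1/2}$ and vanishes at $0$ with its gradient, so $N(x,0^+)\ge3/2$. Thus $N(x,r)\ge3/2-Cr^\eta$, and \eqref{ineq_trans} gives
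\[
H_{w_{x,r/2}}(1/2)\le2^{-1/2}(1+Cr^\eta)H_{w_{x,r}}(1/2).
\]
Iterating and using Proposition \ref{prop_doubling}, we get $\|V_{x,r}\|\le Cr^{1/2}$.

Let $P:=P(Q_{x,r})$. Since $W_{x,r}=P+V_{x,r}$ vanishes at $0$ with its gradient, $|P(0)|+|\nabla P(0)|\le Cr^{1/2}$. Also $|D^2P|\le C\|W_{x,r}\|$. Therefore $\|W_{x,\rho r}\|\le C\rho\|W_{x,r}\|+C_\rho r^{1/2}$. Choosing $\rho$ with $C\rho\le\rho^{1/2}/2$ and iterating, we obtain $\|W_{x,r}\|\le Cr^{1/2}$. Lemma \ref{lemma_Sch}, applied to $W_{x,r}$, gives \eqref{ineq_decay}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main}(i)]
Near a contact point outside $\B$ the gap vanishes identically, so $f_1$ and $f_2$ are analytic by Propositions \ref{prop_hodo} and \ref{prop_Lie}.

Let $x_0\in\B$, and let $\nu$ be the unit normal of $\partial\Omega_{U_j}$. By \eqref{ineq_decay},
\begin{equation}\label{ineq_normal}
|\nu(z)-\nu(x)|\le C|z-x|^{1/2}\qquad\text{for $x\in\B$ and $z\in\partial\Omega_{U_j}$ near }x_0 .
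\end{equation}
Let $z\in\partial\Omega_{U_j}\setminus\B$ be close to $x_0$. Let $x$ be a nearest point of $\B$, and $\varrho:=|z-x|$. In the coordinates at $x$, let $z$ lie over $\xi$. No branching point lies over $B'_{\varrho/2}(\xi)$. So on this ball either $g\equiv0$, or $g>0$ and $\mu\equiv0$. In both cases $W_x$ is an $\mc I$-solution in $B^+_{\varrho/2}(\xi)$ for some $\mc I$, and $|\nabla W_x|_\alpha\le C\varrho^{1/2}$ by \eqref{ineq_decay}. By Proposition \ref{prop_Lie}, $f_j$ is analytic in $B'_{\varrho/4}(\xi)$ and $|D^2f_j|\le C\varrho^{-1/2}$ there.

This gives $|\nu(z)-\nu(z')|\le C|z-z'|^{1/2}$ when $|z-z'|<\varrho/4$. For the other $z'$ the same bound follows from \eqref{ineq_normal}. So $\partial\Omega_{U_j}$ is $C^{1,1/2}$, and the regularity of $U_j$ follows from the Schauder estimates.
\end{proof}

\section{Structure of the branching set}\label{sec_struct}
We keep the notation of Section \ref{sec_freq}. We first relate the frequency to the geometry of $\B$, and then run the covering argument of \cite{NV,DMSV}.

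\subsection{Changing the center}
For $x,x'\in\B_0$ with $|x-x'|\le r/8$, let $\xi(x')\in\R^{d-1}$ be the horizontal part of $(x'-x)/r$ in the frame at $x$. The vertical part is $O(r^\eta)$.

\begin{lemma}\label{lemma_center}
There is $\eta'\in(0,\eta)$ such that, for $r\le r_0$ and $x,x'$ as above, $\|V_{x,r}\|$ and $\|V_{x',r}\|$ are comparable and
\[
\|w_{x',r}-w_{x,r}(\cdot+\xi(x'))\|_{C^1(B^+_{1/4})}\le Cr^{\eta'}\|V_{x,r}\| .
\]
\end{lemma}
\begin{proof}
Call $u$ the difference, and let $S:=\|V_{x,r}\|+\|V_{x',r}\|$. The two frames differ by $O(r^\eta)$. So a point $z\in\partial\Omega_{U_1}$ that lies over $r\xi$ in the frame at $x'$, with $|\xi|\le1/3$, lies over $r(\xi+\xi(x')+O(r^\eta))$ in the frame at $x$. In both frames the pressure at that point is the same multiple of $|\nabla U_1(z)|^2-\Lambda_1$. In both frames the gap is the same multiple of $\dist(z,\partial\Omega_{U_2})$, up to a factor $1+O(r^\eta)$. By \eqref{ineq_V} it follows that $\dive(\nabla u+F)=0$ in $B^+_{1/3}$ for a field $F$ with
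\[
|F|\le Cr^\eta S\ \text{ in }B^+_{1/3},\qquad|u|+|\partial_yu+F_d|\le Cr^{\eta^2}S\ \text{ on }B'_{1/3}.
\]
Extend $u$ by zero to $\{y<0\}$. Its Laplacian is the sum of $-\dive(F\chi_{\{y>0\}})$, a single layer and a double layer. The Newtonian potentials of these three terms are bounded by $Cr^{\eta^2}S$. Subtracting them, we get a harmonic function in $B_{1/3}$, bounded by $CS$ everywhere and by $Cr^{\eta^2}S$ in the lower half-ball. By the three-ball inequality, $|u|\le Cr^cS$ in $B^+_{1/4}$ for some $c>0$. Interpolating with \eqref{ineq_V}, we get $\|u\|_{C^1(B^+_{1/4})}\le Cr^{\eta'}S$. By Proposition \ref{prop_doubling}, this also shows that the two norms are comparable.
\end{proof}

We replace $N$ by the monotone quantity
\[
I(x,r):=\sup_{r'\le r}N(x,r')+r^{\eta'},\qquad\text{and set}\qquad\mc D(x,r):=I(x,r)-I(x,r/2).
\]
The function $I$ is Borel, $3/2\le I\le C$, and $|I-N|\le Cr^{\eta'}$. Moreover $\mc D(x,r)\ge cr^{\eta'}$, so the right-hand side of \eqref{ineq_pinch} is at most $C\mc D(x,r)\|V_{x,r}\|^2$.

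\begin{lemma}\label{lemma_flat}
For $x\in\B_0$ and $r\le r_0$ there is an affine $(d-2)$-plane $T\ni x$ such that
\[
\dist(x',T)^2\le Cr^2\big(\mc D(x,r)+\mc D(x',r)\big)\qquad\text{for all }x'\in\B_0\cap B_{r/8}(x).
\]
\end{lemma}
\begin{proof}
Let $w:=w_{x,r}/\|V_{x,r}\|$. Consider the nonnegative quadratic form
\[
\mathfrak q(\xi):=\min_{c\in\R}\int_{B^+_{1/8}}|\xi\cdot\nabla w-cw|^2,\qquad\xi\in\R^{d-1}.
\]
Use \eqref{ineq_pinch} at $x$ and at $x'$, transfer the second inequality to $w$ by Lemma \ref{lemma_center}, and subtract. This gives $\mathfrak q(\xi(x'))\le C(\mc D(x,r)+\mc D(x',r))$.

We claim that the largest eigenvalue of $\mathfrak q$ is bounded below, if $r_0$ is small. Otherwise some blow-up limit satisfies $\nabla_\xi v=bv$ in $B^+_{1/8}$ for a vector $b$. Then $v=e^{b\cdot\xi}\phi(y)$, where $\phi''=-|b|^2\phi$ and $\phi(0)=\phi'(0)=0$. So $v\equiv0$, a contradiction. We take for $T$ the plane through $x$ orthogonal to the normal at $x$ and to an eigenvector for the largest eigenvalue.
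\end{proof}

\begin{lemma}\label{lemma_span}
If $d=2$, then $x_0$ is isolated in $\B$. If $d\ge3$, then for all $\rho,\delta'>0$ there is $\delta>0$ with the following property. Let $x\in\B_0$, $t\le\delta$, $\lambda\in\R$ and $G\subset\B_0\cap B_{5t}(x)$, and suppose that
\[
\lambda-\delta\le I(\cdot,20t)\le I(\cdot,40t)\le\lambda\quad\text{on }G.
\]
Then either $G$ lies within distance $\rho t$ of an affine $(d-3)$-plane, or $I(x,2t)\ge\lambda-\delta'$.
\end{lemma}
\begin{proof}
Let $d\ge3$, and take a sequence of counterexamples with $\delta\to0$. Let $v$ be a blow-up limit with centers $x$ and radii $r=40t$. Each $G$ contains $d-1$ points, each at distance at least $\rho t$ from the affine span of the previous ones. Their horizontal parts converge, along a subsequence, to affinely independent points $\xi_1,\dots,\xi_{d-1}\in\overline{B'_{1/8}}$. We may assume that $\lambda$ converges too. By \eqref{ineq_pinch}, \eqref{eq_Nv} and Lemma \ref{lemma_center},
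\begin{equation}\label{eq_homog}
(X-\xi_i)\cdot\nabla v=\lambda v\qquad(i=1,\dots,d-1)
\end{equation}
in $B^+_{1/4}(\xi_i)$. By analyticity in $\{y>0\}$, this holds in all of $B^+_{1/2}$.

The set $\{\xi:v(\xi,0)=\partial_yv(\xi,0)=0\}$ contains $0$. By \eqref{eq_homog}, it is locally invariant under dilations centered at each $\xi_i$. If the $\xi_i$ were linearly independent, it would contain a neighborhood of $0$, and $v$ would vanish identically. So $0$ is an affine combination of the $\xi_i$, and $X\cdot\nabla v=\lambda v$. By \eqref{eq_Nv}, $I(x,2t)-\lambda\to0$, a contradiction.

Let $d=2$, and suppose that $x_j\to x_0$ with $x_j\in\B\setminus\{x_0\}$. Blow up with centers $x_j$ and radii $8|x_j-x_0|$. Since $\mc D(x_0,r)\to0$, we obtain \eqref{eq_homog} with $|\xi_1|=1/8$. As above, this gives $v\equiv0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theo_main}(ii)}
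By Lemma \ref{lemma_span} we may assume $d\ge3$. For a measure $\nu$, let
\[
\beta_\nu^2(x,u):=\inf_Tu^{-d}\int_{B_u(x)}\dist(\cdot,T)^2\,d\nu,
\]
where $T$ ranges over the affine $(d-2)$-planes. We use the following two results.

\begin{theorem}[{\cite[Theorem 3.4]{NV}, \cite{AT}}]\label{theo_Reif}
\leavevmode
\begin{enumerate}[(a)]
\item There are dimensional constants $\delta_*,C_*>0$ with the following property. Let $B_{t_i}(x_i)\subset B_2$ be disjoint balls and $\nu:=\sum_it_i^{d-2}\delta_{x_i}$. If $\int_{B_r(z)}\int_0^r\beta_\nu^2(x,u)\frac{du}u\,d\nu(x)\le\delta_*r^{d-2}$ for all $B_r(z)\subset B_2$, then $\nu(B_1)\le C_*$.
\item Let $E$ be a Borel set with $\mc H^{d-2}(E)<\infty$, and let $\nu$ be the restriction of $\mc H^{d-2}$ to $E$. If $\int_0^1\beta_\nu^2(x,u)\frac{du}u<\infty$ for $\nu$-a.e.\ $x$, then $E$ is $(d-2)$-rectifiable.
\end{enumerate}
\end{theorem}

\textbf{Step 1. A packing estimate.}
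We claim that there is $\delta'>0$ with the following property. Let $R\le r_0/40$ be a power of $2$. Let $B_{t_i}(x_i)$ be finitely many disjoint balls with
\[
x_i\in\B_0,\qquad t_i\le R,\qquad|x_i-x_j|\le R,\qquad I(x_i,40R)-I(x_i,4t_i)\le\delta'.
\]
Then $\sum_it_i^{d-2}\le C_*(2R)^{d-2}$.

Let $\nu_t:=\sum_{t_i\le t}t_i^{d-2}\delta_{x_i}$. We prove by induction on the powers of two $t\le2R$ that $\nu_t(B_t(z))\le C_*t^{d-2}$ for all $z$. This is trivial for small $t$. Assume it up to $t/2$. By covering and disjointness,
\begin{equation}\label{ineq_coarse}
\nu_{\min\{u,t\}}(B_{2u}(z'))\le Cu^{d-2}\qquad\text{for all }z'\text{ and all }u\le2t .
\end{equation}
Let $\nu$ be the restriction of $\nu_t$ to $B_t(z)$; the sums below run over its atoms. By Lemma \ref{lemma_flat},
\begin{equation}\label{ineq_beta}
\beta_\nu^2(x_i,u)\le Cu^{2-d}\int_{B_u(x_i)\setminus\{x_i\}}\big(\mc D(x_i,8u)+\mc D(x',8u)\big)\,d\nu(x').
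\end{equation}
By disjointness, only pairs of atoms with $t_i,t_j\le u$ contribute. By monotonicity of $I$, we have $\int_{t_i}^{4R}\mc D(x_i,8u)\frac{du}u\le\delta'$. So Fubini's theorem and \eqref{ineq_coarse} give, for $r\le2t$,
\[
\int_{B_r(z')}\int_0^r\beta_\nu^2\,\frac{du}u\,d\nu\le C\sum_{x_i\in B_{2r}(z'),\ t_i\le r}t_i^{d-2}\int_{t_i}^r\mc D(x_i,8u)\frac{du}u\le C\delta'r^{d-2}.
\]
If $C\delta'\le\delta_*$, Theorem \ref{theo_Reif}(a) completes the induction.

\textbf{Step 2. Counting separated points.}
In this step $\rho,s,t,R,R_0$ are powers of $2$. Let $\rho<1$ be a dimensional constant, to be chosen. Take $\delta'$ from Step 1 and $\delta$ from Lemma \ref{lemma_span}, and fix $R_0\le\min\{\delta,r_0/40\}$ and $s\le R_0$. Let $\mathfrak n(\lambda)$ be the supremum of $(s/R)^{d-2}\#E$ over all $R\in[s,R_0]$ and all $s$-separated sets $E\subset\B_0$ with
\[
\operatorname{diam}E\le R,\qquad I(\cdot,40R)\le\lambda\ \text{ on }E.
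\]
This number is finite, and it is $0$ for $\lambda<3/2$.

Take such $R$ and $E$. For $x\in E$ let $G(x,t):=\{z\in E\cap B_{5t}(x):I(z,20t)\ge\lambda-\delta\}$. Let $t_x$ be the largest $t\in[s,R]$ such that $G(x,t)$ lies within distance $\rho t$ of a $(d-3)$-plane, and let $t_x:=s$ if there is none. If $t_x<R$, then Lemma \ref{lemma_span} with $t=2t_x$ gives $I(x,4t_x)\ge\lambda-\delta'$. By Vitali's lemma there are disjoint balls $B_{t_i}(x_i)$, with $t_i=t_{x_i}$, such that the balls $B_{5t_i}(x_i)$ cover $E$. If some $t_i$ equals $R$, there is only one ball. Otherwise Step 1 applies. In both cases $\sum_it_i^{d-2}\le CR^{d-2}$, with $C$ dimensional.

If $\rho t_i<s$, then $E\cap B_{5t_i}(x_i)$ has at most $C_\rho$ points. Otherwise, $G(x_i,t_i)$ splits into $C\rho^{3-d}$ sets of diameter at most $\rho t_i$. The rest of $E\cap B_{5t_i}(x_i)$ splits into $C$ sets of diameter at most $t_i/2$, on which $I(\cdot,20t_i)<\lambda-\delta$. Summing over $i$, we get
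\[
\mathfrak n(\lambda)\le C_\rho+C\rho\,\mathfrak n(\lambda)+C\,\mathfrak n(\lambda-\delta),
\]
again with $C$ dimensional. We choose $\rho$ with $C\rho\le1/2$. After finitely many iterations we obtain a bound for $\mathfrak n(\sup I)$ that does not depend on $s$.

\textbf{Step 3. Conclusion.}
By Step 2, an $s$-separated subset of $\B_0\cap B_R(z)$ has at most $C(R/s)^{d-2}$ points, for all $s\le R\le R_0$ and all $z$. By compactness of $\B\cap D'$, this gives the volume estimate. It also shows that the restriction $\nu$ of $\mc H^{d-2}$ to $\B_0$ satisfies $\nu(B_u(z))\le Cu^{d-2}$. Inequality \eqref{ineq_beta} holds for this measure at every point of $\B_0$. Therefore
\[
\int\!\!\int_0^{R_0}\beta_\nu^2(x,u)\,\frac{du}u\,d\nu(x)\le C\int\!\!\int_0^{R_0}\mc D(x,8u)\,\frac{du}u\,d\nu(x)\le C\nu(\B_0)<\infty,
\]
and $\B_0$ is rectifiable by Theorem \ref{theo_Reif}(b).\qed

\subsection{Optimality}
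The example below is of the conformal type introduced in \cite{DSV2}. We check its minimality by a calibration, in the spirit of \cite{ABD}.

\begin{proposition}\label{prop_sharp}
Let $d\ge2$, $n\ge2$ and $\Lambda_1=\Lambda_2=1$, with arbitrary $k_j$. There is a minimizer, in a suitable domain $D$, such that $\B$ is a nonempty open subset of a $(d-2)$-plane and $\partial\Omega_{U_1}$ is not $C^{1,\eta}$ for any $\eta>1/2$.
\end{proposition}
\begin{proof}
On a small upper half-disc let $\Psi(\zeta):=\int_0^\zeta e^{i\sqrt z}\,dz=\zeta+\frac{2i}3\zeta^{3/2}+O(|\zeta|^2)$. It maps the negative axis into itself, with $|\Psi'|\le1$. It maps the positive axis onto a curve $x_d=(\frac23+o(1))x_1^{3/2}$, with $|\Psi'|=1$. For $x_d\ge0$, let $u(x):=\im\Psi^{-1}(x_1+ix_d)$ on the image of $\Psi$, and $u:=0$ below the curve. Extend $u$ oddly in $x_d$. The boundary value $q(\xi)$ of $|\nabla u|^2-1$ is nonnegative, and it vanishes for $x_1\ge0$. For a small $b>0$, let $D$ be the neighborhood $\{|\xi|<b,\ |u|<b\}$ of the origin.

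For $0<|t|\le b$, let $p(\xi,t)$ be the value of $\nabla u$ at the point over $\xi$ where $u=t$. Harmonicity gives $2\partial_1p_1+\partial_t|p|^2=0$. The field $\Phi(\xi,t):=\int_0^tp(\xi,t')\,dt'$ is Lipschitz, since $|\partial_1p|\le C|t|^{-1/2}$. Let $v\in u+H^1_0(D)$; by truncation we may assume $|v|\le b$. Almost everywhere on $\{v\ne0\}$,
\[
2\dive\big[\Phi(\xi,v)\big]-q=2p(\xi,v)\cdot\nabla v-|p(\xi,v)|^2+1\le|\nabla v|^2+1 .
\]
Almost everywhere on $\{v=0\}$, the left-hand side is $-q\le0$. Equality holds in both cases when $v=u$. The integral of the left-hand side depends only on the boundary values of $v$, so $u$ minimizes $\int_D|\nabla v|^2+|\{v\ne0\}|$. Comparing with $v=|V_1|-|V_2|$, we see that $U=(u^+e_1,u^-e_1,0,\dots,0)$ is a minimizer. Its branching set is $D\cap\{x_1=x_d=0\}$.
\end{proof}

\end{document}
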